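\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{theorem}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\dual}{\vee}
\DeclareMathOperator{\an}{an}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\res}{res}

\begin{document}
\title[\'Etale local structure of connections]{\'Etale local structure of connections on nonarchimedean curves}
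\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The convergence polygon of a connection on a $p$-adic Berkovich curve is controlled by a locally finite graph, and Kedlaya showed that it is constant near every point of type 4. We prove a corresponding statement about the connection itself: it is \'etale-locally trivial outside a locally finite graph with vertices of type 2. Moreover, at every interior point it is \'etale-locally a direct sum of rank 1 twists of connections satisfying the Robba condition. No hypothesis on solvability, Frobenius structures or exponents is needed. In any dimension, an integrable connection depends \'etale-locally on no more variables than the Abhyankar rank of the point.
\end{abstract}

\maketitle

\section*{Introduction}

A connection on a $p$-adic curve has a basis of horizontal sections near each classical point. This fails at the other points of the Berkovich curve, and since the work of Dwork and Robba the failure has been measured by radii of convergence. Baldassarri \cite{bal} proved that the smallest radius is continuous. Pulita \cite{pul} and Poineau--Pulita \cite{pp2} proved that the whole convergence polygon is controlled by a locally finite graph. Kedlaya sharpened this by showing that the polygon is constant near every point of type 4 \cite[Theorems~4.5.15, 5.3.8]{k}.

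Radii are numerical invariants. Descriptions of the connection itself have mostly required it to be \emph{solvable}, that is, to have maximal radius at the point under study. The local monodromy theorem of Andr\'e, Mebkhout and Kedlaya \cite{andre, meb, k-mono}, in the form \cite[Theorem~3.8.21]{k}, says that a solvable connection on a germ of annulus satisfies the Robba condition after a finite cover; see \cite{k-fam} for a version in families. A solvable connection at a point of type 4 even becomes trivial after a finite cover \cite[\S 4.6]{k}. In the last remark of \cite{k}, Kedlaya asks for a version of the monodromy theorem for arbitrary connections. He observes that the obvious guess, that every connection is \'etale-locally Robba, is false, and leaves open how to repair it. His stated aim is to show that connections coming from discrete representations of the fundamental group are representative of the general case.

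This paper answers that question and strengthens the theorem on type 4 points. Let $M$ be a connection on a curve $X$ over an algebraically closed field of mixed characteristic $(0,p)$. The main results are as follows.
\begin{itemize}
\item
At every point of type 4, $M$ is \'etale-locally trivial. Its germ is thus given by a representation of a finite $p$-group, and the convergence polygons of all tensor constructions on $M$ are constant on a single neighborhood; see \S\ref{subsec:type4}.
\item
The set of points where $M$ is not \'etale-locally trivial is a locally finite graph with vertices of type 2; see Theorem~\ref{T:graph}. Off this graph, $M$ therefore comes from an \'etale local system with finite local monodromy.
\item
At every interior point of $X$, we have \'etale-locally
\[
M \cong \bigoplus_i L_i \otimes P_i,
\]
where $L_i$ has rank 1 and $P_i$ satisfies the Robba condition; see Theorem~\ref{T:main}. So rank 1 connections are the only obstruction to the guess above.
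\item
On a smooth space of any dimension, an integrable connection is \'etale-locally at $x$ a pullback from a space whose dimension is the Abhyankar rank $d(x)$. In particular it is \'etale-locally trivial if $d(x)=0$; see Theorem~\ref{T:descent}.
\end{itemize}

The proofs take the results of \cite{k} as input, including the constancy of the polygon at type 4 points. The combination of Tannakian groups with refined modules goes back to \cite{andre} and \cite{k}. We apply it over the strict local ring, where differential Galois groups are connected and one can test on adjoint representations. This gives the first two results, and gives the third projectively. The main work is to remove the projective ambiguity at points of type 2. We do so with a reciprocity law modelled on geometric class field theory \cite{serre}. The induction on dimension follows the pattern of \cite{k-ss4}.

Two cases are not settled here. At boundary points of a curve we obtain only the projective statement. In higher dimension we do not treat points with $d(x) \geq 2$ beyond the reduction just described.

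\section{Preliminaries}

\setcounter{theorem}{0}
\begin{notation}
Throughout, $K$ is an algebraically closed complete nonarchimedean field of characteristic $0$ with residue field $k$ of characteristic $p>0$. Put $|p| = p^{-1}$ and $\omega = p^{-1/(p-1)}$. The letter $\Omega$ denotes an algebraically closed complete extension of $K$. A \emph{curve} is a separated strictly $K$-analytic space which is rig-smooth of pure dimension 1; it may have a boundary. A \emph{connection} is a vector bundle with integrable connection. For a closed form $\eta$, put $L(\eta) = (\calO, d+\eta)$; this is trivial if and only if $\eta = \dlog v$ for a unit $v$. We cite \cite{k} in its version of August 2014.
\end{notation}

\subsection{Neighborhoods}

We recall some standard facts from \cite[\S\S 2.3, 3.4, 3.6]{ber} and \cite{ducros}.

\begin{defn}
A property holds \emph{\'etale-locally at $x$} if it holds after pullback along an \'etale map $(X',x') \to (X,x)$. Germs of such maps correspond to finite extensions of $\calH(x)$ \cite[Theorem~3.4.1]{ber}. If $X$ is a curve and $x$ is not of type 1, then $\calO_{X,x}$ is a henselian field, dense in $\calH(x)$. The direct limit $F_x$ of the fields $\calO_{X',x'}$ is an algebraic closure of it, and is a differential field with constants $K$.
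\end{defn}

\begin{defn}
Each point $x$ of a curve has a basis of \emph{standard neighborhoods}. For types 1 and 4 these are open discs, and for type 3 they are open annuli. For type 2 they have the form
\[
U = C^{\an} \setminus \bigcup_{a \in S} B_a.
\]
Here $C$ is a smooth projective curve with good reduction $\overline{C}$, and $x$ is the point over the generic point of $\overline{C}$. The set $S \subset \overline{C}(k)$ is finite with at least two elements. We write $D_a$ for the residue disc at $a$ and $t_a$ for a coordinate on it. Each $B_a$ is either a closed disc $|t_a| \leq r$ or all of $D_a$, and the latter occurs only if $x$ is a boundary point. The \emph{skeleton} of $U$ consists of $x$ and the skeleta of the annuli $D_a \setminus B_a$.
\end{defn}

\subsection{The Robba condition}

We use a formulation which is visibly stable under pullback.

\begin{defn}
A \emph{test disc} in $X$ is a morphism $\gamma$ from the open unit disc over some $\Omega$ to $X_\Omega$. A connection $M$ is \emph{Robba} if $\gamma^* M$ is trivial for every test disc. It is \emph{solvable at $x$} if this holds for the test discs whose image in $X$ is $\{x\}$. Both conditions are stable under pullbacks, duals, tensor products, subquotients and extensions.
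\end{defn}

\begin{defn} \label{D:radius}
Let $x$ be a point of type 2 or 3 on a curve. Choose $t \in \calO_{X,x}$ such that $\calH(x)$ is a finite unramified extension of the completion of $K(t)$ for a Gauss norm. A differential module $V$ over $\calH(x)$ then has \emph{intrinsic subsidiary radii} in $(0,1]$, the least of which is $IR(V)$ \cite[\S 2.2]{k}. They are the normalized radii of convergence of horizontal sections on the generic disc at $x$. Every test disc over $x$ factors through a generic disc, because $t$ pulls back to a unit. Hence $V$ is solvable if and only if $IR(V) = 1$.

One calls $V$ \emph{pure} if its subsidiary radii coincide, and \emph{refined} if $IR(\End V) > IR(V)$. Refined modules are pure. We have $IR(V^\dual) = IR(V)$ and $IR(V \otimes W) \geq \min\{IR(V), IR(W)\}$, and $IR$ does not decrease on passing to submodules.
\end{defn}

\begin{prop} \label{P:known}
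Let $x$ be of type 2 or 3, and let $M$ be a connection near $x$.
\begin{enumerate}
\item[(a)] The stalk $M_x$ is uniquely a direct sum of pure modules of distinct radii over $\calO_{X,x}$.
\item[(b)] Suppose $M_x$ is pure of radius $s<1$. Over some finite tamely ramified extension of $\calH(x)$, it is a direct sum of refined modules $V_i$ with $IR(V_i^\dual \otimes V_j) = s$ for $i \neq j$. Subsidiary radii are unchanged by such extensions.
\item[(c)] The function $IR(M, \cdot)$ is continuous on the skeleton of a standard neighborhood.
\end{enumerate}
\end{prop}
\begin{proof}
Part (a) is the Dwork--Robba decomposition \cite{dr}; see \cite[Lemma~5.4.1(a)]{k} or \cite{pp3}. For (b) and (c), see \cite[Proposition~2.2.9, Theorem~5.3.8]{k}.
\end{proof}

\begin{lemma} \label{L:skeleton}
A connection on a standard neighborhood $U$ of a point $x$ of type 2 or 3 is Robba if and only if it is solvable at every point of the skeleton.
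\end{lemma}
\begin{proof}
A test disc misses the skeleton of $U_\Omega$. For an annulus, this holds because the coordinate pulls back to a unit. For $x$ of type 2, the test disc lies in a single residue disc: in positive genus no point of a disc can map to $x$, and in genus 0 we use $\# S \geq 2$. The annulus case then applies. Each component of the complement of the skeleton is an open disc. If the connection is solvable at its boundary point, it is trivial on that disc by Dwork's transfer theorem \cite[Proposition~4.3.8]{k} and the continuity of radii. The converse is clear.
\end{proof}

\begin{lemma} \label{L:solvable Robba}
If $M$ is solvable at a point $x$ of type 2 or 3, then $M$ is \'etale-locally Robba at $x$.
\end{lemma}
\begin{proof}
Suppose $x$ is of type 3. On either side of $x$, the function $-\log IR$ has the form $ar+b$ in the logarithmic radius $r$, with $a \in \QQ$ and $b \in \log|K^\times|$ \cite[Propositions~3.6.3, 3.6.6]{k}. It vanishes at a value $r \notin \log|K^\times|$, so $a=b=0$.

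Suppose $x$ is of type 2, and choose a standard neighborhood. By transfer, $M$ is trivial on $D_a$ for $a \notin S$. On each annulus $D_a \setminus B_a$ we have $IR \to 1$ towards $x$. Let $\calR_a^{\inte}$ be the ring of germs of functions on this annulus, at the end $x$, whose Laurent coefficients have norm at most 1. It is henselian with residue field $k((t_a))$. By the local monodromy theorem (\cite[Theorem~3.8.21]{k}, \cite[Theorem~22.1.4]{k-book}), $M$ becomes Robba on the germ of annulus attached to some finite separable extension $\ell_a$ of $k((t_a))$.

By Krasner's lemma, there is a finite Galois extension of $k(\overline{C})$ whose completions above each such $a$ contain $\ell_a$. The corresponding unramified extension of $\calH(x)$ defines $(X',x')$. For a branch $b$ at $x'$ over $a$, the map $\calR_a^{\inte} \to \calR_b^{\inte}$ factors through the extension attached to $\ell_a$, by the henselian property. So $M$ is Robba on a germ of annulus along every branch at $x'$. Apply Lemma~\ref{L:skeleton} to a small standard neighborhood of $x'$.
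\end{proof}

\begin{lemma} \label{L:scalar}
Let $V$ be a connection of rank $n$ on a closed disc or annulus, with $\End V$ trivial.
\begin{enumerate}
\item[(a)] We have $V \cong L(\eta)^{\oplus n}$ for some $\eta$. If $\det V$ is trivial, then $\eta = \frac{1}{n} \dlog u$ for a unit $u$.
\item[(b)] In the case of the unit disc with $\det V$ trivial, $V$ is trivial on $|t| < |n|\omega$.
\item[(c)] In the case of a disc, $V$ is \'etale-locally trivial at every point of each strictly smaller disc.
\end{enumerate}
\end{lemma}
\begin{proof}
Evaluation at a rational point identifies the algebra of horizontal endomorphisms with a matrix algebra. Its matrix units split $V$ into isomorphic line bundles, which are free. This gives (a). For (b), normalize $u(0)=1$. Then $|u-1| \leq |t|$, so the series for $u^{1/n}$ converges when $|t| < |n|\omega$. For (c), write $\eta = dG$ on a smaller closed disc. For $m$ large, $\exp(p^m G)$ converges there, and adjoining its $p^m$-th root trivializes $L(dG)$.
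\end{proof}

\section{Differential modules over strict local rings}

In this section $x$ is a point of a curve which is not of type 1. Every differential module over $F_x$, and every morphism of such, descends to an \'etale neighborhood of $x$.

\subsection{A lemma on linear groups}

\begin{lemma} \label{L:adjoint}
Let $V$ be an irreducible differential module over $F_x$. Then $\End V$ lies in the Tannakian category generated by finitely many irreducible modules $W$, each of rank greater than $1$ and admitting an embedding $W \hookrightarrow \End W$. If no such $W$ exists, then $V$ has rank $1$.
\end{lemma}
\begin{proof}
We use Picard--Vessiot theory \cite{vdps}. The differential Galois group $G$ of $V$ is connected because $F_x$ is algebraically closed. It is reductive because $V$ is irreducible. Its center $Z$ acts by scalars, so $\End V$ is a representation of $G/Z$, a product of simple adjoint groups. The Lie algebras $W$ of the factors are irreducible representations, and each embeds into $\End W$ by the adjoint map. Their sum is a faithful representation of $G/Z$, so it generates all representations of $G/Z$. If there are no factors, then $G$ acts by scalars.
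\end{proof}

\subsection{Points of type 4} \label{subsec:type4}

\begin{theorem} \label{T:type4}
Every connection on a curve is \'etale-locally trivial at every point of type 4.
\end{theorem}
\begin{proof}
Suppose there is a module $W$ as in Lemma~\ref{L:adjoint}. Passing to an \'etale neighborhood, we may assume that $W$ and the embedding $W \hookrightarrow \End W$ are defined on a closed disc containing $x$. Let $\rho(x)$ be the diameter of $x$, and let $s_i(N,\cdot)$ denote the radii of optimal convergence of a connection $N$ on this disc. By \cite[Theorem~4.5.15]{k}, the functions $s_i(N, \cdot)$ are constant near $x$.

A disc of radius greater than $\rho(x)$ around a generic lift of $x$ is the base extension of a neighborhood of $x$. Horizontal sections on discs commute with base extension \cite[Lemma~4.3.3]{k}. Hence the number of $i$ with $s_i(N,x) > \rho(x)$ is at most $\dim_K H^0(N_x)$. This dimension is $0$ for $N=W$, and $1$ for $N = \End W$ by Schur's lemma.

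Let $y$ be the point above $x$ of diameter $\rho$, with $\rho$ slightly larger than $\rho(x)$. The intrinsic subsidiary radii of $N$ at $y$ are $\min\{1, s_i(N,x)/\rho\}$ \cite[Proposition~4.3.7]{k}. Thus $W$ has no subsidiary radius equal to 1 at $y$, and $\End W$ has at most one. By Proposition~\ref{P:known}(a,b), $W$ is a sum of refined modules over a tame extension of $\calH(y)$. The projectors span a trivial submodule of $\End W$, so there is only one summand. Hence $IR(\End W, y) > IR(W,y)$, which contradicts $W \hookrightarrow \End W$.

So all irreducible modules over $F_x$ have rank 1. The \'etale neighborhoods of $x$ are cofinally discs, so these modules are trivial by Lemma~\ref{L:scalar}(c). For the same reason, every form has a primitive in $F_x$. Hence extensions of trivial modules split.
\end{proof}

\begin{cor}
Let $x \in X$ be of type 4.
\begin{enumerate}
\item[(a)] Taking horizontal sections over $F_x$ is an equivalence from germs of connections at $x$ to finite-dimensional $K$-linear representations, with open kernel, of the absolute Galois group of $\calH(x)$. This group is pro-$p$.
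\item[(b)] Given a connection $M$ and a triangulation of $X$, there is one neighborhood of $x$ on which the convergence polygon of every subquotient of every $M^{\otimes i} \otimes (M^\dual)^{\otimes j}$ is constant.
\end{enumerate}
\end{cor}
\begin{proof}
Part (a) follows by Galois descent. The group is pro-$p$ because $\calH(x)$ has divisible value group and algebraically closed residue field.

For (b), trivialize $M$ near $x$ by a finite Galois cover with a single point over $x$. The irreducible representations of its group give finitely many connections. By \cite[Theorem~4.5.15]{k}, their radii are constant on a small open disc $D$ around $x$. On $D$, every subquotient in question is a direct sum of copies of these. Its radii, truncated at the radius of $D$, are therefore constant on $D$. A radius which exceeds that of $D$ at one point is constant on $D$ by its definition.
\end{proof}

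\subsection{Points of types 2 and 3}

\begin{hypothesis}
In this subsection, $x$ is of type 2 or 3. Call a module over $F_x$ \emph{potentially solvable} if it descends to a solvable module on some \'etale neighborhood. This class is stable under duals, tensor products, subquotients and extensions.
\end{hypothesis}

\begin{lemma} \label{L:refined}
Let $V$ be a differential module over $\calO_{X,x}$ which is irreducible over $F_x$. Then $V$ is solvable or refined.
\end{lemma}
\begin{proof}
This is essentially \cite[Lemma~5.4.1(b)]{k}; we give a proof. By Proposition~\ref{P:known}(a), $V$ is pure, say of radius $s<1$. Let $A \subseteq \End V$ be the sum of the pure components of radius greater than $s$. Write $V = V_1 \oplus \cdots \oplus V_m$ over a tame extension of $\calH(x)$ as in Proposition~\ref{P:known}(b). For $i \neq j$, the module $V_i^\dual \otimes V_j$ has radius $s$, while its endomorphism module has larger radius. So it is pure of radius $s$, and $A$ becomes $\prod_i \End V_i$ over this extension.

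Thus $A$ is a differential subalgebra of $\End V$ whose center is \'etale of degree $m$ over $\calO_{X,x}$. Over $F_x$ the center has $m$ orthogonal idempotents. Idempotents in a commutative differential ring are horizontal, so $m=1$.
\end{proof}

\begin{prop} \label{P:projective}
\'Etale-locally at $x$, every connection $M$ is a direct sum of connections $M_i$ with $\End M_i$ Robba.
\end{prop}
\begin{proof}
A module $W$ with $W \hookrightarrow \End W$ cannot be refined. By Lemmas~\ref{L:adjoint} and~\ref{L:refined}, $\End V$ is therefore potentially solvable for every irreducible $V$ over $F_x$.

For irreducible $V,V'$, write $V \sim V'$ if $H = V^\dual \otimes V'$ is potentially solvable. This is an equivalence relation. Suppose $V \not\sim V'$. On every sufficiently small \'etale neighborhood, $\End H$ is solvable and $H$ is not, so $H$ is pure of radius less than 1. By Proposition~\ref{P:known}(a), every extension of the trivial module by $H$ splits. Hence there are no nonsplit extensions between $V$ and $V'$.

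It follows that $M = \bigoplus_i M_i$ over $F_x$, where the constituents of each $M_i$ are mutually equivalent. Then $\End M_i$ is potentially solvable, and we conclude by Lemma~\ref{L:solvable Robba}.
\end{proof}

\section{Modules of cyclic type}

A connection $V$ with $\End V$ Robba is said to be of \emph{cyclic type}, as in \cite{k}. We show that at an interior point such a $V$ is \'etale-locally Robba once its determinant is trivial.

\subsection{Approximation by Kummer twists}

\begin{hypothesis}
In this subsection, $R$ is either $\calH(x)$ for a point of type 2, with $t$ as in Definition~\ref{D:radius}, or the ring of functions on a closed annulus $|t| \in J$. In the second case $IR$ denotes the minimum over the skeleton. In both cases $R$ is a principal ideal domain, and we put $|f\,dt/t| = |f|$ for the supremum norm.
\end{hypothesis}

We recall Frobenius antecedents \cite[Lemma~2.3.3, Propositions~2.3.4, 3.5.3]{k}. The group $\mu_p$ acts on $R$ with $t \mapsto \zeta t$. Its invariants $R^{(1)}$ form a ring of the same kind, with coordinate $t^p$. If $IR(N) > \omega$, then $\mu_p$ acts on $N$ by Taylor series, compatibly with tensor products. The invariants form a differential module $N'$ over $R^{(1)}$ with pullback $N$ and $IR(N') = IR(N)^p$. The pullback of an arbitrary module of radius $s$ over $R^{(1)}$ has radius at least $\min\{s^{1/p}, ps\}$. We write $R^{(m)}$ for the $m$-th iterate.

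\begin{lemma} \label{L:small}
For $\epsilon>0$ there exists $s(\epsilon) < 1$, depending only on $\epsilon$ and $p$, with the following property. If $IR(L(\eta)) > s(\epsilon)$, then $\eta = \dlog v + \theta$ with $v \in R^\times$ and $|\theta| \leq \epsilon$.
\end{lemma}
\begin{proof}
Choose $m$ with $p^{-m} \leq \epsilon$ and put $s(\epsilon) = \omega^{1/p^m}$. Then $L(\eta)$ is the pullback of some $L(f \dlog t^{p^m})$ over $R^{(m)}$ of radius greater than $\omega$. This forces $|f| \leq 1$ \cite[Proposition~2.2.6]{k}. Take $\theta = p^m f\,dt/t$.
\end{proof}

\begin{lemma} \label{L:approx}
Let $V$ have rank $n$ over $R$, with $IR(\End V) = 1$ and $\det V$ trivial. For every $s<1$ there exists $u \in R^\times$ with $IR(V \otimes L(-\frac{1}{n} \dlog u)) > s$.
\end{lemma}
\begin{proof}
Put $q = p^m$. The $m$-th antecedent $A$ of $\End V$ is an Azumaya algebra over $R^{(m)}$ with a derivation, and $IR(A)=1$. It is split by $R = R^{(m)}[t]$. So its Brauer class over the fraction field is a symbol $(t^q, w)$ of degree $q$.

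Modulo $q$-th powers, $w$ lies in a subfield of transcendence degree 1 over $K$ containing $t^q$. Indeed, in the first case $R^{(m)}$ is the completion of such a field. In the second, every nonzero element is a Laurent polynomial times a unit arbitrarily close to 1. By Tsen's theorem the symbol vanishes. As $R^{(m)}$ is a principal ideal domain, $A$ is a matrix algebra.

Derivations of a matrix algebra are inner. Hence $A = \End V_m$ for a free differential module $V_m$ whose connection matrix has trace zero. By Lemma~\ref{L:scalar}(b), applied within generic discs, $IR(V_m) \geq |n|\omega$. This bound is independent of $m$, so the pullback $W$ of $V_m$ to $R$ has $IR(W) > s$ for $m$ large.

The isomorphism of algebras $\End W \cong \End V$ comes from an $R$-linear isomorphism $W \cong V$. The two connections then differ by a scalar form $\eta$, so $V \cong W \otimes L(\eta)$. Taking determinants gives $n\eta = \dlog u$.
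\end{proof}

\subsection{Annuli}

On an annulus, a sufficiently good approximation is already exact.

\begin{lemma} \label{L:gap}
Let $J$ be a closed interval in the interior of $J'$. There exists $s<1$ with the following property. If $w$ is a unit on $|t| \in J'$ and $IR(L(\frac{1}{n} \dlog w)) > s$, then on $|t| \in J$ this connection is isomorphic to $L(\lambda\,dt/t)$ with $\lambda \in \ZZ_p \cap \frac{1}{n}\ZZ$. In particular, its radius there is $1$.
\end{lemma}
\begin{proof}
Take $s = s(\epsilon)$ with $\epsilon \leq 1$, and write $\frac{1}{n} \dlog w = \dlog v + \theta$ as in Lemma~\ref{L:small}. The residue $\lambda$ of $\theta$ lies in $\frac{1}{n}\ZZ$ and has norm at most 1. Termwise integration gives $\theta = \lambda\,dt/t + dG$ on $|t| \in J$, with $|G| \leq c\epsilon$ for a constant $c$ depending only on $J$ and $J'$. If $c\epsilon < \omega$, then $\exp G$ converges.
\end{proof}

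\begin{lemma} \label{L:annulus}
Let $V$ be of cyclic type and rank $n$ on an open annulus, with $\det V$ trivial.
\begin{enumerate}
\item[(a)] On each closed subannulus there is a unit $u$ such that $V \otimes L(-\frac{1}{n} \dlog u)$ has radius $1$.
\item[(b)] Suppose the annulus is $r < |t| < 1$. There exist $r' < 1$ and $w \in K(t)^\times$, with all finite zeros and poles in $|t| < r'$, with the following property. For every $\rho<1$ close to $1$ there is a holomorphic form $\xi$ on the disc $|t| \leq \rho$ such that $V \otimes L(-\frac{1}{n} \dlog w - \xi)$ has radius $1$ on $r' \leq |t| \leq \rho$.
\end{enumerate}
\end{lemma}
The point of (b) is that $w$ does not depend on $\rho$.
\begin{proof}
For (a), use Lemma~\ref{L:approx} on a larger closed subannulus to find units $u_m$ whose twists have radius tending to 1. The connection $L(\frac{1}{n} \dlog (u_m/u_{m'}))$ is a summand of the Hom between two of these twists. By Lemma~\ref{L:gap}, it has radius 1 on the given subannulus for all $m,m' \geq m_0$. So the twist by $u_{m_0}$ has radius arbitrarily close to 1 there.

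For (b), fix $r < r_1 < r_2 < r_3 < r_4 < 1$ in $|K^\times|$, and take $u_0$ as in (a) for $[r_1,r_4]$. Changing $u_0$ by an $n$-th power, we may assume it is a Laurent polynomial. Write $u_0 = w u^+$, where $w$ has its finite zeros and poles in $|t|<r_1$ and $u^+$ is a unit on $|t| \leq r_4$.

For $\rho > r_4$, take $u$ as in (a) for $[r_1,\rho]$. By Lemma~\ref{L:gap}, after multiplying $u$ by some $t^e$ with $e/n \in \ZZ_p$, we may assume that $L(\frac{1}{n}\dlog(u/u_0))$ is trivial on $[r_2,r_3]$. Then $L(\frac{1}{n}\dlog(u/w))$ on $r_2 \leq |t| \leq \rho$ glues with $L(\frac{1}{n} \dlog u^+)$ on $|t| \leq r_3$. The result is a rank 1 connection $L(\xi)$ on $|t| \leq \rho$. Take $r' = r_2$.
\end{proof}

\subsection{A reciprocity law}

At a point of type 2, the twists of Lemma~\ref{L:approx} need not stabilize. We instead construct a cover in advance, and use the twists only to verify that it works.

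\begin{prop} \label{P:lift}
Let $x$ be an interior point of type 2 or 3. Let $V$ be of cyclic type near $x$, with $\det V$ trivial. Then $V$ is \'etale-locally Robba at $x$.
\end{prop}

For type 3, apply Lemma~\ref{L:annulus}(a) and adjoin $u^{1/n}$. The rest of this subsection treats type 2.

\begin{hypothesis}
Let $V$ have rank $n$ on a standard neighborhood $C^{\an} \setminus \bigcup_{a \in S} B_a$, and let $g$ be the genus of $C$. For $a \in S$, fix $w_a$ as in Lemma~\ref{L:annulus}(b) for the annulus $D_a \setminus B_a$. Let $\Delta$ be the divisor on $C$ which is the sum of the divisors of the $w_a$ on the discs $D_a$. Let $F$ be the algebraic closure of $K(C)$ in $F_x$, a valued field. Let $Q_0 \in C(F)$ be the tautological point; it reduces to the generic point of $\overline{C}$.
\end{hypothesis}

\begin{lemma} \label{L:jacobian}
There exist $Q_1,\dots,Q_g \in C(F)$ with reductions outside $S$, a divisor $Z$ over $K$ disjoint from $\Delta$, and $f \in F(C)^\times$ with
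\[
\operatorname{div}(f) = Q_0 - n(Q_1 + \cdots + Q_g) - Z.
\]
\end{lemma}
\begin{proof}
This is clear for $g=0$. Otherwise fix $O \in C(K)$, and choose $\beta \in \Pic^0(C)(F)$ with $n\beta = [Q_0-O]$. The classes of effective divisors meeting $S$ form a closed subset of $\Pic^g(\overline{C})$ of dimension $g-1$. Since $k$-points are Zariski dense and lift to $K$, there is $\alpha \in \Pic^g(C)(K)$ such that $\beta+\alpha$ reduces outside this subset. Write $\beta+\alpha = [Q_1 + \cdots + Q_g]$, and let $Z$ represent $[O] - n\alpha$ and avoid $\Delta$.
\end{proof}

\begin{defn}
Choose $h \in F^\times$ with $h^n = f(\Delta)$. Let $Y$ be a smooth projective curve whose function field is a finite subextension of $F/K(C)$ over which $f$, $h$ and the $Q_j$ are defined. View the $Q_j$ as maps $Y \to C$, and let $y \in Y^{\an}$ be the point given by the valuation of $F$. Near $y$, the map $Q_0$ is an \'etale neighborhood of $x$.
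\end{defn}

For $r \in |\Omega^\times|$, let $\Lambda \subset \Omega\langle z/r \rangle$ be the group of elements $\log b$, where $b$ is a unit with $b(0)=1$. It contains every element of norm less than $\omega$ which vanishes at $0$.

\begin{lemma} \label{L:residue}
Let $\rho_1 < \rho_2$. Let $\Psi(z,t)$ be a unit on $\{|z| \leq r,\ |t| \leq \rho_2\}$ with $\Psi(0,t) = 1$. Let $b_j \in \Omega\langle z/r\rangle$ have norm less than $\rho_1$, let $e_j \in \ZZ$, and put
\[
\Phi = \Psi \prod_j \left( \frac{t-b_j(z)}{t-b_j(0)} \right)^{e_j}.
\]
Take residues in $t$ on the annulus $\rho_1 \leq |t| \leq \rho_2$.
\begin{enumerate}
\item[(a)] For $|c| < \rho_1$, we have $\res(\log \Phi \cdot \dlog(t-c)) = \log \Psi(z,c)$.
\item[(b)] For a unit $v(t)$ on $|t| \leq \rho_2$, we have
\[
\res(\log \Phi \cdot \dlog v) = -\sum_j e_j \log \frac{v(b_j(z))}{v(b_j(0))}.
\]
\item[(c)] For a Laurent polynomial $v(t)$ which is a unit on the annulus, $\res(\log \Phi \cdot \dlog v) \in \Lambda$.
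\end{enumerate}
\end{lemma}
\begin{proof}
The logarithm of each fraction involves only negative powers of $t$, so it contributes nothing in (a). The term $\log \Psi$ is holomorphic on the disc, which gives (a) and shows that it contributes nothing in (b). For the fractions in (b), put $G = \log(v/v(0))$ and use $\res(\ell\,dG) = -\res(G\,d\ell)$. Part (c) follows by factoring $v$ into linear factors.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:lift}]
By Lemma~\ref{L:solvable Robba}, it suffices to show that $Q_0^* V$ is solvable at $y$. Let $\gamma$ be a test disc over $y$, with coordinate $z$, and work over its field $\Omega$. Write $Q_j(z)$ for $Q_j(\gamma(z))$, and similarly $h(z)$ and $f_z$. Nonzero elements of $K(Y)$ pull back to units on the disc. Fix $r < r' < 1$ in $|\Omega^\times|$. We show that $\gamma^* Q_0^* V$ is trivial on $|z| \leq r$.

\emph{Step 1: a function close to $1$.}
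A function bounded by 1 on an open disc has constant reduction. So each $Q_j(z)$ stays in one residue disc of $C_\Omega$. Let $T_0$ be the set of these residue classes; it is disjoint from $S$. Choose $\rho_0<1$ such that for $|z| \leq r'$, each $Q_j(z)$ lies in the subdisc $|t_a| \leq \rho_0$ of its residue disc.

Put $e_0 = 1$ and $e_j = -n$ for $j>0$. The function $\Phi = f_z/f_0$ equals 1 at $z=0$ and has divisor $\sum_j e_j (Q_j(z) - Q_j(0))$. For $|z| \leq r'$ it is therefore a unit on the complement of the discs $|t_a| \leq \rho_0$ with $a \in T_0$. On this complement we get $|\Phi - 1| \leq r/r'$ for $|z| \leq r$. So $\log \Phi$ is analytic there and bounded by a constant $c$. Fix $\epsilon>0$ with $c\epsilon < \omega$.

\emph{Step 2: global and local forms.}
By Lemma~\ref{L:approx}, there is $\eta = \frac{1}{n} \dlog u$ with $IR(V \otimes L(-\eta), x) > s(\epsilon)$. Changing $u$ by an $n$-th power, we may take $u \in K(C)$. Let $T$ be the union of $S$, $T_0$, and the reductions of the zeros and poles of $u$. Choose $\rho_0 < \rho_1 < \rho_2 < 1$ in $|K^\times|$ close to 1, and put $A_a = \{\rho_1 \leq |t_a| \leq \rho_2\}$ for $a \in T$. We may assume that the zeros and poles of $u$ lie in the discs $|t_a|<\rho_1$. By Proposition~\ref{P:known}(c), we may also assume that $V \otimes L(-\eta)$ has radius greater than $s(\epsilon)$ on each $A_a$.

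For $a \in T$ we define a form $\eta_a$ such that $V \otimes L(-\eta_a)$ has radius 1 on $A_a$.
\begin{itemize}
\item For $a \in S$, put $\eta_a = \frac{1}{n} \dlog w_a + \xi_a$ as in Lemma~\ref{L:annulus}(b), with $\xi_a$ holomorphic on $|t_a| \leq \rho_2$.
\item For $a \notin S$, the connection $\End V$ is trivial on $D_a$. By Lemma~\ref{L:scalar}(a), $V \cong L(\eta_a)^{\oplus n}$ on $|t_a| \leq \rho_2$, where $\eta_a = \frac{1}{n} \dlog u_a$ for a unit $u_a$ on this disc.
\end{itemize}
Then $L(\eta - \eta_a)$ has radius greater than $s(\epsilon)$ on $A_a$. By Lemma~\ref{L:small},
\[
\eta = \eta_a + \dlog v_a + \theta_a \quad \text{on } A_a, \qquad |\theta_a| \leq \epsilon.
\]
After a small perturbation, $v_a$ is a Laurent polynomial in $t_a$.

\emph{Step 3: the residue theorem.}
For each $z$, the form $\log \Phi \cdot \eta$ is analytic on the complement of the discs $|t_a| < \rho_1$ with $a \in T$. Its residues on the $A_a$ therefore sum to zero (see \cite{coleman}, or approximate by rational forms). The term $\res_a(\log \Phi \cdot \theta_a)$ vanishes at $z=0$ and has norm less than $\omega$, so it lies in $\Lambda$. So does $\res_a(\log \Phi \cdot \dlog v_a)$, by Lemma~\ref{L:residue}(c). Hence
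\begin{equation} \label{eq:reciprocity}
\sum_{a \in T} \res_a(\log \Phi \cdot \eta_a) \in \Lambda.
\end{equation}

For $a \in S$, the function $\log \Phi$ is holomorphic on $D_a$, so $\xi_a$ contributes nothing. By Lemma~\ref{L:residue}(a), the terms with $a \in S$ sum to
\[
\frac{1}{n} \log \frac{f_z(\Delta)}{f_0(\Delta)} = \log \frac{h(z)}{h(0)} \in \Lambda.
\]
Let $a_j$ be the residue class of $Q_j(z)$. By Lemma~\ref{L:residue}(b), the other terms sum to
\[
-\sum_{j=0}^g \frac{e_j}{n} \log \frac{u_{a_j}(Q_j(z))}{u_{a_j}(Q_j(0))}.
\]
For $j>0$ we have $e_j/n = -1$, so the summand lies in $\Lambda$. By \eqref{eq:reciprocity}, the summand for $j=0$ lies in $\Lambda$ too. Differentiating in $z$, we find that $\gamma^* Q_0^* \eta_{a_0}$ is the logarithmic derivative of a unit on $|z| \leq r$. Since $V \cong L(\eta_{a_0})^{\oplus n}$ on $|t_{a_0}| \leq \rho_2$, the connection $\gamma^* Q_0^* V$ is trivial on $|z| \leq r$.
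\end{proof}

\section{Berkovich curves}

We now assemble the local results. Throughout this section, $M$ is a connection on a curve $X$.

\subsection{The decomposition theorem}

\begin{theorem} \label{T:main}
Let $x \in X$.
\begin{enumerate}
\item[(a)] \'Etale-locally at $x$, $M$ is a direct sum of connections of cyclic type.
\item[(b)] If $x$ is not a boundary point, then \'etale-locally at $x$ we have $M \cong \bigoplus_i L_i \otimes P_i$, with $L_i$ of rank $1$ and $P_i$ Robba.
\end{enumerate}
\end{theorem}
\begin{proof}
For types 1 and 4, $M$ is \'etale-locally trivial, by Cauchy's theorem and Theorem~\ref{T:type4}. For types 2 and 3, part (a) is Proposition~\ref{P:projective}. Let $M_i$ be a summand, of rank $n_i$. After shrinking, $\det M_i \cong L(n_i \eta_i)$ for some form $\eta_i$. Put $L_i = L(\eta_i)$, and apply Proposition~\ref{P:lift} to $P_i = M_i \otimes L_i^\dual$.
\end{proof}

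\begin{cor}
Let $x$ be an interior point not of type 1. Suppose that the differential Galois group of $M$ over $F_x$ has no nontrivial character, as holds if it is semisimple. Then $M$ is \'etale-locally Robba at $x$.
\end{cor}
\begin{proof}
In the preceding proof, each $\det M_i$ is \'etale-locally trivial, so we may take $\eta_i = 0$.
\end{proof}

\begin{cor}
Suppose $X$ is open in $C^{\an}$ for a smooth projective curve $C$, and let $Z \subseteq X$ be compact. There is a finite morphism $C' \to C$ of smooth projective curves such that the pullback of $M$ has the form $\bigoplus_i L_i \otimes P_i$ on an open neighborhood of each point above $Z$.
\end{cor}
\begin{proof}
Let $x \in Z$. By Krasner's lemma, there is a finite Galois cover of $C$ whose germ at each point above $x$ factors through the \'etale neighborhood in Theorem~\ref{T:main}(b). This cover works above an open neighborhood of $x$, since finite morphisms are closed. Finitely many such neighborhoods cover $Z$. Take $C'$ to dominate the corresponding covers, and recall that the Robba condition survives any pullback.
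\end{proof}

\begin{remark}
Neither factor in Theorem~\ref{T:main}(b) can be omitted. The need for the $L_i$ is Kedlaya's example $L(\lambda\,dt/t)$ with $\lambda \in K \setminus \QQ_p$. The rank 2 unipotent connection on an annulus attached to $\log t$ has differential Galois group $\mathbb{G}_a$ at points of the skeleton. So it is not \'etale-locally a sum of rank 1 connections.
\end{remark}

\subsection{The locus of infinite monodromy}

\begin{defn}
Let $\Sigma(M)$ be the set of points at which $M$ is not \'etale-locally trivial. It is closed, because \'etale maps are open. For $\pi$ \'etale we have $\Sigma(\pi^* M) = \pi^{-1}\Sigma(M)$.
\end{defn}

\begin{lemma} \label{L:edge}
If $N$ is of cyclic type on an open annulus, then $\Sigma(N)$ is either empty or the whole skeleton.
\end{lemma}
\begin{proof}
By Lemma~\ref{L:scalar}(c), $\Sigma(N)$ lies in the skeleton. Suppose it omits a point of the skeleton. Being closed, it omits a point $x$ of type 3. The tame extensions of $\calH(x)$ are generated by roots of $t$. So after pullback along some $t \mapsto t^m$, the monodromy group of $\End N$ at $x$ is a finite $p$-group.

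If this group were nontrivial, it would have a character of order $p$. This would give a nontrivial rank 1 summand of a tensor power of $\End N$ near $x$, with trivial $p$-th power. That summand is Robba, and Lemma~\ref{L:gap} with $n=p$ shows that it is trivial, a contradiction. So $\End N$ is trivial on a subannulus.

By the Christol--Mebkhout theory of exponents \cite{cm}, a Robba connection which is trivial on a subannulus has exponent zero. On each closed subannulus it then has the form $d + A\,dt/t$ with $A$ constant and nilpotent (\cite[Lemma~3.4.19, Theorem~3.4.20]{k}, \cite{ks}). Triviality near $x$ forces $A=0$.

Thus on each closed subannulus around $x$, Lemma~\ref{L:scalar}(a) gives $N \cong L(\lambda\,dt/t + dG)^{\oplus n}$. The connection $L(dG)$ is \'etale-locally trivial, as in Lemma~\ref{L:scalar}(c). Hence $L(\lambda\,dt/t)$ has finite order at $x$, so $\lambda \in \QQ$. It is then \'etale-locally trivial everywhere.
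\end{proof}

\begin{theorem} \label{T:graph}
The set $\Sigma(M)$ is a closed, locally finite graph in $X$ consisting of points of types 2 and 3. Its isolated points, endpoints and branch points are all of type 2.
\end{theorem}
\begin{proof}
Points of types 1 and 4 lie outside the closed set $\Sigma(M)$. Let $x$ be of type 2 or 3. Choose an \'etale neighborhood $\pi \colon (U,x') \to (X,x)$, with $U$ standard, on which Theorem~\ref{T:main}(a) holds. Apply Lemmas~\ref{L:scalar}(c) and~\ref{L:edge} to the summands. They show that $\Sigma(\pi^* M)$ lies in the skeleton of $U$, and that it contains or misses each open edge. For type 3, the skeleton is a single open edge through $x'$.

Near $x'$, the map $\pi$ is finite onto a neighborhood of $x$, and it carries germs of segments at $x'$ onto germs of segments at $x$. So near $x$, the set $\Sigma(M)$ is empty or is the union of $x$ with finitely many segments issuing from it. For type 3, it is empty or contains both branches at $x$.
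\end{proof}

\begin{remark}
The hypothesis $p>0$ is necessary for Theorems~\ref{T:type4} and~\ref{T:graph}. In residue characteristic 0, the field $\calH(x)$ at a point of type 4 is algebraically closed. Yet $L(c\,dt)$ is nontrivial at $x$ when $|c|$ is large.
\end{remark}

\section{Higher-dimensional spaces}

Theorem~\ref{T:type4} can be applied to the fibres of a smooth morphism. It then removes one variable at a time.

\subsection{Descent to the Abhyankar rank}

\begin{defn}
For a point $x$ of a $K$-analytic space, let $d(x)$ be the sum of the residual transcendence degree of $\calH(x)/K$ and the rational rank of $|\calH(x)^\times|/|K^\times|$. This invariant is additive in towers. On a curve it vanishes exactly at the points of types 1 and 4. The points with $d(x)=0$ also play a special role in Berkovich's integration theory \cite{ber-int}.
\end{defn}

\begin{theorem} \label{T:descent}
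Let $M$ be a connection on a smooth boundaryless space $X$, and let $x \in X$. \'Etale-locally at $x$, $M$ is the pullback of a connection along a smooth morphism to a smooth space of dimension $d(x)$. In particular, $M$ is \'etale-locally trivial at $x$ if $d(x)=0$, and Theorem~\ref{T:main}(b) holds at $x$ if $d(x) = 1$.
\end{theorem}
\begin{proof}
Suppose $m = \dim_x X > e = d(x)$. By induction, it suffices to descend $M$ \'etale-locally along a smooth map $\pi \colon X \to Y$ with $\dim Y = m-1$ and $d(\pi(x)) = e$.

\emph{Step 1: a fibration.}
Choose \'etale coordinates $t_1,\dots,t_m$ at $x$. Choose $f_1,\dots,f_e \in \calO_{X,x}$ whose residues and norms account for $d(x)$. The determinant $\det(\partial f_i/\partial t_j + \epsilon \delta_{ij})_{i,j \leq e}$ at $x$ is monic in $\epsilon$, so it is nonzero for some small $\epsilon \in K$. Replace $t_i$ by $f_i + \epsilon t_i$ for $i \leq e$, and put $\pi = (t_1,\dots,t_{m-1})$. Then $y = \pi(x)$ has $d(y) = e$.

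Let $\Omega$ be a completed algebraic closure of $\calH(y)$, and let $\overline{x}$ be a point above $x$ in the fibre over $\Omega$. It has type 1 or 4. By Cauchy's theorem or Theorem~\ref{T:type4}, the restriction of $M$ to this fibre is \'etale-locally trivial at $\overline{x}$. The field $\calH(\overline{x})$ is the completion of an algebraic extension of $\calH(x)$. By Krasner's lemma, after passing to an \'etale neighborhood of $x$, we may assume that $M$ is trivial on a disc around $\overline{x}$ in the fibre.

\emph{Step 2: a relative disc.}
After an \'etale base change on $Y$, there is $T \in \calO_{X,x}$ which is a coordinate on a disc around $\overline{x}$. For type 1, take $T = t_m$. For type 4, approximate a coordinate to within less than the diameter of $\overline{x}$.

The map $(\pi,T) \colon X \to Y \times \mathbb{A}^1$ is \'etale at $x$. Its extension of completed residue fields becomes trivial over $\Omega$. By Krasner's lemma, it becomes trivial after a further \'etale base change on $Y$. We may thus assume that $X$ is open in $Y \times \mathbb{A}^1$.

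Algebraic elements are dense in $\Omega$. So after another base change, a translation and a scaling, we may assume that $|T(x)| < 1$ and that $M$ is trivial on the disc $|T| \leq 1$ over $\Omega$. It is then trivial on this disc over $\calH(y)$, since the Taylor solutions at $T=0$ are defined over $\calH(y)$. By compactness, after shrinking $Y$ we have $Y \times \{|T| \leq 1\} \subseteq X$.

\emph{Step 3: nearby fibres.}
Choose a power $q$ of $p$ with $\omega^{1/q} > |T(x)|$. Approximate a horizontal basis on the fibre over $y$ by sections defined over a neighborhood of $y$. Over a small affinoid neighborhood of $y$, these sections form a basis in which the action of $\partial/\partial T$ is $\nabla_T = \partial/\partial T + N$ with $|N| \leq |q!|$.

The operators $\partial/\partial T$ and $(\partial/\partial T)^q$ have norms at most $1$ and $|q!| = \omega^{q-1}$. Hence $|\nabla_T^q| \leq \omega^{q-1}$. As $|i!| \geq \omega^i$, we get $|\nabla_T^i/i!| = O(\omega^{-i/q})$. For each basis vector $v$, the series $\sum_i (-T)^i \nabla_T^i(v)/i!$ therefore converges on $|T| < \omega^{1/q}$. These series form a basis killed by $\nabla_T$ on a neighborhood of $x$. By integrability, the matrices of the other derivations in this basis are independent of $T$. So $M$ is a pullback from $Y$.
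\end{proof}

\end{document}
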